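# A sharp reverse Minkowski theorem: Harder–Narasimhan slopes and theta series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a Euclidean lattice of rank $n$ all of whose sublattices have determinant at least $1$. Regev and Stephens-Davidowitz asked whether $\sum_{v\in L}e^{-t|v|^2}$ is always largest for $L=\mathbb Z^n$, and proved this when $t$ or $1/t$ is at least of order $n$. We prove it, with uniqueness of the maximizer, for all $t$ outside a compact interval that does not depend on $n$. This determines the exact constant in the reverse Minkowski theorem in every sufficiently large dimension. It also gives the sharp rate at which the Harder–Narasimhan measure of a lattice controls its number of small sections.

## 1. Introduction

A Euclidean lattice $L$ of rank $n$ is a Hermitian vector bundle on $\operatorname{Spec}\mathbb Z$, of degree $-\log\det L$. It has Harder–Narasimhan slopes $\mu_1\ge\dots\ge\mu_n$ [St, Gr]. Chen [Ch] organized these into a functorial $\mathbb R$-filtration and a probability measure $\nu_L=\frac1n\sum\delta_{\mu_i}$.

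There are two basic questions about these invariants. The first is how they behave under tensor product. This was Bost's conjecture, recently proved by Chen and Yuan [CY]. The second is how precisely they control small sections, as counted by
$$\theta_L(t)=\sum_{v\in L}e^{-t|v|^2},\qquad h^0_\theta(L)=\log\theta_L(\pi).$$
This is the reverse Minkowski problem [DR, RS24, Bo], and it is our subject.

Call $L$ *weakly stable* if all its sublattices have determinant at least $1$, that is, if $\mu_1\le0$. Every integral lattice is weakly stable. Following [RS24], call $L$ *stable* if moreover $\det L=1$. Regev and Stephens-Davidowitz proposed the sharp inequality
$$\theta_L(t)\le\theta_{\mathbb Z^n}(t)\qquad(L\text{ weakly stable},\ t>0).\tag{RM}$$

### Previous results

* Regev and Stephens-Davidowitz [RS24] proved (RM) for $t\ge(n+2)/2$ and for $t\le2\pi^2/(n+2)$. With Eisenberg they proved an averaged version, for Epstein zeta functions [ERS]. To my knowledge no larger range of $t$ was known for general lattices.
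* Let $\eta^*(L)=\inf\{u>0:\theta_L(\pi u^2)\le3/2\}$. The reverse Minkowski theorem [RS24], conjectured by Dadush, gives $\eta^*(L)\le10(\log n+2)$ for weakly stable $L$. The optimal order $O(\sqrt{\log n})$ was obtained recently; see [SLC], which uses log-concave lifts of the uniform measure on a torus. The first open question in [RS24] is whether the true bound is $\eta^*(\mathbb Z^n)=\sqrt{(\log n)/\pi}+o(1)$.
* The inequality (RM) is known for all $t$ for special families of integral lattices, such as unimodular lattices of rank at most $32$; see [U1, U2, U3]. Scalar Poisson-summation certificates cannot prove it for $n\ge8$ [Ko].

### New results

**Theorem 1.** *There is an absolute constant $t_0>\pi$ such that, for every $n$ and every weakly stable lattice $L$ of rank $n$,*
$$\theta_L(t)\le\theta_{\mathbb Z^n}(t)\qquad\text{whenever } t\ge t_0\ \text{ or }\ t\le\pi^2/t_0 .$$
*Equality at one such $t$ holds only if $L$ is isometric to $\mathbb Z^n$.*

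In the previously known range $t\ge(n+2)/2$, the zero vector carries all but an exponentially small part of the mass of $\mathbb Z^n$. Theorem 1 covers the transition at $t\approx\log n$. It also reaches the range where the mass is exponentially large in $n$.

**Corollary 2 (the exact reverse Minkowski constant).** *For all sufficiently large $n$, every weakly stable lattice of rank $n$ satisfies $\eta^*(L)\le\eta^*(\mathbb Z^n)$, with equality only for $\mathbb Z^n$.*

**Corollary 3 (short vectors).** *There is an absolute $c>0$ such that, if $L$ is weakly stable of rank $n$ and $0<m\le cn$, then every ball of radius $\sqrt m$ contains at most $(2en/m)^m$ points of $L$.*

For an integer $1\le m\le n/2$, the lattice $\mathbb Z^n$ has at least
$$2^m\binom nm\ge\frac{e^{-m^2/n}}{e\sqrt m}\Big(\frac{2en}m\Big)^m$$
vectors of length $\sqrt m$. So both the exponent and the constant $2e$ in Corollary 3 are sharp.

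**Theorem 4 (arbitrary lattices).** *Let $L$ be any Euclidean lattice of rank $n$. With an absolute constant $C$,*
$$0\le\frac1n h^0_\theta(L)-\int\max(\mu,0)\,d\nu_L(\mu)\le C\int\exp\big(-\pi e^{2|\mu|}\big)\,d\nu_L(\mu).$$
*If all slopes satisfy $|\mu_i|\ge\frac12\log(t_0/\pi)$, then*
$$h^0_\theta(L)\le h^0_\theta\Big(\bigoplus_i e^{-\mu_i}\mathbb Z\Big),$$
*with equality only if $L$ is isometric to this orthogonal sum.*

Orthogonal sums of rank-one lattices show that, for every $\nu_L$, the first upper bound is optimal up to the value of $C$.

The constant $t_0$ is effective but very large. I do not prove (RM) in the remaining interval $\pi^2/t_0<t<t_0$.

### Method

As in [SW, RS24], we maximize $\theta_L(t)$ over the compact set of stable lattices. A maximizer on the boundary splits, so the task is to exclude interior maximizers. In [RS24] this is done by averaging the second variation over all directions, which requires $t\gtrsim n$. Interior local maxima do exist for some parameters [HMTVZ].

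Our new step, Proposition 10, uses only $O(n\sqrt t)$ directions, selected from the third derivatives of a smooth periodic function. An entropy argument shows that the other directions are negligible. This argument uses the global maximality of $L$, through the Harder–Narasimhan filtrations of its deformations.

**Notation.** We write $A[x]=\langle Ax,x\rangle$. The Hilbert–Schmidt norm is $\|\cdot\|$ and the operator norm is $\|\cdot\|_{\rm op}$. The Euclidean space of symmetric $n\times n$ matrices is $\mathrm{Sym}$. The letter $C$ denotes absolute constants, whose value may change. Put $\phi=\log\theta_{\mathbb Z}$.

## 2. Preliminaries

We use three standard facts; see [RS24, §2] and [Gr]. Quotient lattices carry the quotient metric.

**(F1) Poisson summation.** We have $\theta_L(t)=(\pi/t)^{n/2}(\det L)^{-1}\theta_{L^*}(\pi^2/t)$. Moreover $\sum_{v\in L}e^{-t|v-x|^2}\le\theta_L(t)$ for every $x$.

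**(F2) Splitting.** For a primitive sublattice $L'$ we have $\theta_L(t)\le\theta_{L'}(t)\theta_{L/L'}(t)$. Equality holds only if $L$ is the orthogonal sum $L'\oplus L/L'$.

**(F3) Stability.** Every lattice has a Harder–Narasimhan filtration by primitive sublattices. Its graded pieces are stable lattices scaled by the factors $e^{-\mu_i}$, in increasing order. The stable lattices of rank $n$ form a compact set, preserved by duality.

If $L$ is stable and has a primitive sublattice $0\ne L'\ne L$ of determinant $1$, then $L'$ and $L/L'$ are stable. If there is no such $L'$, we call $L$ *strictly stable*. In that case all nearby lattices of determinant $1$ are stable.

The *discrete Gaussian at $t$* is the random vector $X\in L$ with $\mathbb P(X=v)=e^{-t|v|^2}/\theta_L(t)$. Completing the square and using (F1) gives
$$\mathbb E e^{\langle y,X\rangle}\le e^{|y|^2/4t},\qquad\text{and hence}\qquad \mathbb E XX^T\le\frac1{2t}I.\tag{1}$$

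The next lemma rests on the duplication formula for theta functions, which was used in a similar way in [RS17].

**Lemma 5.** *Let $X,X'$ be independent discrete Gaussians at $t$. Put $Z=X+X'$ and $W=X-X'$, and let $c$ be their common class in $L/2L$. Given $c$, the vectors $Z$ and $W$ are independent and identically distributed. The random matrix $\Sigma=\mathbb E[WW^T\mid c]$ satisfies, for all $A\in\mathrm{Sym}$,*
$$\mathbb E\Sigma=2\,\mathbb EXX^T,\qquad \mathbb E\|\Sigma\|^2=2\operatorname{Var}|X|^2,\qquad \operatorname{Var}\langle A,\Sigma\rangle\le2\operatorname{Var}A[X].$$

*Proof.* The pair $(Z,W)$ ranges over all $(z,w)\in L^2$ with $z\equiv w \pmod{2L}$, with probability proportional to $e^{-t|z|^2/2}e^{-t|w|^2/2}$. This proves the first assertion. The formula for $\mathbb E\Sigma$ is clear. Conditional independence gives
$$\mathbb E\|\Sigma\|^2=\mathbb E\langle Z,W\rangle^2=\mathbb E\big(|X|^2-|X'|^2\big)^2$$
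and
$$\mathbb E\langle A,\Sigma\rangle^2=\mathbb E\,A[Z]A[W]=\mathbb E\big(A[X]+A[X']\big)^2-4\,\mathbb E\langle AX,X'\rangle^2 .$$
In the second line, drop the last term and subtract $(2\,\mathbb EA[X])^2$. ∎

**Lemma 6.** *Let $U$ be a discrete random vector with $\mathbb E|U|^2<\infty$. Let $G_1,\dots,G_k\sim N(0,rI)$ be independent of each other and of $U$. For $|\lambda|\le1$ put $Y=(\lambda U+G_1,\dots,\lambda U+G_k)$. If $f(U,Y)$ is integrable and $\psi(y)=\log\mathbb Ee^{f(U,y)}$, then*
$$\mathbb Ef(U,Y)\le\frac{k}{2r}\mathbb E|U|^2+\mathbb E\psi(Y).$$

*Proof.* Write $D$ for relative entropy. The Gibbs variational inequality gives
$$\mathbb E[f(U,Y)\mid Y]\le D(P_{U|Y}\|P_U)+\psi(Y).$$
The mean of the first term on the right is the mutual information $I(U;Y)$. With $\gamma$ the law of $(G_1,\dots,G_k)$,
$$I(U;Y)=\mathbb E\,D(P_{Y|U}\|\gamma)-D(P_Y\|\gamma)\le\frac{k\lambda^2}{2r}\mathbb E|U|^2.\qquad∎$$

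## 3. Extremal lattices

Fix $N\ge1$. No constant will depend on $N$. Define
$$\Phi(t)=\max\Big\{\tfrac1n\log\theta_L(t): L\text{ stable of rank }n,\ 1\le n\le N\Big\}.$$
This function is convex, continuous and strictly decreasing, and $\Phi\ge\phi$. A lattice attaining the maximum is called *extremal at $t$*. By (F1) and (F3),
$$\Phi(t)=\tfrac12\log(\pi/t)+\Phi(\pi^2/t).\tag{2}$$
By (F2) and (F3), every lattice of rank $n\le N$ satisfies
$$\log\theta_L(t)\le\sum_{i=1}^n\Phi(te^{-2\mu_i}).\tag{3}$$

**Lemma 7.** *Let $L$ be extremal at $t$, with discrete Gaussian $X$. If $L$ is not strictly stable, it is an orthogonal sum of two extremal lattices of smaller rank. If $L$ is strictly stable, then $\mathbb EXX^T=sI$ for some $s>0$, and*
$$\mathbb E\,A[X]^2\le\frac st\|A\|^2\qquad\text{for all traceless }A\in\mathrm{Sym}.$$

*Proof.* In the first case take $L'$ as in (F3). Then
$$n\Phi(t)=\log\theta_L(t)\le\log\theta_{L'}(t)+\log\theta_{L/L'}(t)\le n\Phi(t).$$
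So both pieces are extremal, and the equality case of (F2) applies.

In the second case let $A$ be traceless. The function $u\mapsto\log\theta_{e^{uA/2}L}(t)$ has a local maximum at $0$. Its first derivative there is $-t\,\mathbb EA[X]$, which must vanish for all such $A$. So $\mathbb EXX^T=sI$. Its second derivative is
$$t^2\operatorname{Var}A[X]-t\,\mathbb E A^2[X]=t^2\,\mathbb EA[X]^2-ts\|A\|^2,$$
which must be at most $0$. ∎

We need a crude exponential bound. Bounds of this form follow from [RS24] together with the slicing theorem [KL], and also from [SLC]. We include a short direct proof, suggested by the lifts of [SLC].

**Lemma 8.** *Every stable lattice of rank $n$ has $\theta_L(\pi)\le2^{n/2}$.*

*Proof.* Since $N$ is arbitrary, it suffices to show $\Phi(\pi)\le\frac12\log2$. Let $L$ be extremal at $\pi$ and of least rank. Then so is $L^*$. By Lemma 7, their discrete Gaussians have covariances $sI$ and $s^*I$. Differentiating (F1) at $t=\pi$ gives $s+s^*=1/(2\pi)$. Exchanging $L$ and $L^*$ if necessary, we may assume $s\ge1/(4\pi)$.

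Put $M(x)=\mathbb Ee^{2\pi\langle x,X\rangle}$. Since $2X=Z+W$, Lemma 5 gives
$$M(2x)=\mathbb E\Big(\mathbb E\big[e^{2\pi\langle x,Z\rangle}\mid c\big]^2\Big)\ge\big(\mathbb Ee^{2\pi\langle x,Z\rangle}\big)^2=M(x)^4 .$$
Hence
$$M(x)\ge\lim_{k\to\infty} M(x/2^k)^{4^k}=e^{2\pi^2s|x|^2}\ge e^{\pi|x|^2/2}.$$
On the other hand,
$$\frac1{M(x)}=\theta_L(\pi)\,\frac{e^{-\pi|x|^2}}{\sum_{v\in L}e^{-\pi|x-v|^2}} .$$
The $L$-translates of the last fraction sum to $1$, so its integral is $\det L=1$. Therefore
$$\theta_L(\pi)=\int \frac{dx}{M(x)}\le\int e^{-\pi|x|^2/2}dx=2^{n/2}.\qquad∎$$

The next lemma is the main use of global maximality.

**Lemma 9.** *Let $L$ be extremal at $t$. For $0\le A\le I$ and $0<h\le t/2$,*
$$\log\mathbb Ee^{hA[X]}\le2\big(\Phi(t-h)-\Phi(t)\big)\operatorname{tr}A .$$

*Proof.* Let $Q=I-\frac htA$ and $\tilde L=Q^{1/2}L$, and let $\tilde\mu_i$ be the slopes of $\tilde L$. Then $\mathbb Ee^{hA[X]}=\theta_{\tilde L}(t)/\theta_L(t)$.

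Since $L$ is stable, the squared determinant of a rank-$k$ sublattice of $\tilde L$ is at least the product of the $k$ smallest eigenvalues of $Q$. That product is at least $(1-h/t)^k$. It is also at least $\det Q\ge\exp(-\frac{2h}t\operatorname{tr}A)$. Applying these two bounds to steps of the Harder–Narasimhan filtration of $\tilde L$ gives
$$te^{-2\tilde\mu_i}\ge t-h\quad\text{for all }i,\qquad\sum_{\tilde\mu_i>0}2\tilde\mu_i\le\frac{2h}t\operatorname{tr}A .$$
If $\tilde\mu_i\le0$, then $\Phi(te^{-2\tilde\mu_i})\le\Phi(t)$. If $\tilde\mu_i>0$, convexity of $\Phi$ on $[t-h,t]$ and the inequality $1-e^{-x}\le x$ give
$$\Phi(te^{-2\tilde\mu_i})-\Phi(t)\le\frac{2t\tilde\mu_i}{h}\big(\Phi(t-h)-\Phi(t)\big).$$
Sum over $i$, apply (3) to $\tilde L$, and use $\log\theta_L(t)=n\Phi(t)$. ∎

## 4. The key proposition

**Proposition 10.** *There is an absolute constant $t_1$ with the following property. Let $L$ be stable of rank $n\ge2$, with discrete Gaussian $X$ at $t$. Suppose that for some $s>0$:*

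* **(A)** $\mathbb EXX^T=sI$;
* **(B)** $\mathbb EA[X]^2\le\frac st\|A\|^2$ *for all traceless* $A\in\mathrm{Sym}$;
* **(C)** $\operatorname{Var}|X|^2\le27sn$;
* **(D)** $\log\mathbb Ee^{hA[X]}\le6e^{3h}s\operatorname{tr}A$ *for all $0\le A\le I$ and $0<h\le t/2$.*

*Then $t<t_1$.*

The proof uses a periodic function whose Hessian is bounded everywhere and has large trace at the origin. We build it with the regularization of Lasry and Lions [LL].

### 4.1. A periodic function

Put $\alpha=1/(16\pi e)$.

**Lemma 11.** *Let $L\subset\mathbb R^n$ be stable. There are $r\in[\alpha/2,1/2]$ and a smooth $L$-periodic function $g$ with the following properties. Let $G\sim N(0,rI)$, and define $H(x)\in\mathrm{Sym}$ and linear maps $T(x):\mathbb R^n\to\mathrm{Sym}$ by*
$$H(x)=\mathbb E\,D^2g(x+G),\qquad T(x)u=\partial_uD^2g(x).$$

1. $\|D^2g(x)\|_{\rm op}\le1$ *and* $\|T(x)\|_{\rm op}\le C$.
2. $\|H(x)-H(y)\|\le C|x-y|$ *and* $\|T(x)-T(y)\|\le C|x-y|$.
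3. $\operatorname{tr}H(0)\ge\alpha n$.
4. $\int_0^1H(\lambda v)[v]\,d\lambda=0$ *for every* $v\in L$.

*Proof.* Let $d(y)=\operatorname{dist}(y,L)$, and define the periodic function
$$g_0(x)=\max_y\Big(\tfrac14d(y)^2-\tfrac12|x-y|^2\Big).$$
The function $g_0+\frac12|x|^2$ is a supremum of affine functions, so it is convex. Also
$$g_0(x)-\tfrac12|x|^2=\max_y\Big(\tfrac14\big(d(y)^2-|y|^2\big)-|x-y/2|^2\Big).$$
Since $d(y)^2-|y|^2=\min_{v\in L}(|v|^2-2\langle v,y\rangle)$, the expression being maximized is nonpositive and jointly concave in $(x,y)$. So $g_0-\frac12|x|^2$ is concave, and
$$\tfrac14d(x)^2\le g_0(x)\le\tfrac12|x|^2 .$$
Let $\Gamma\sim N(0,I)$, write $P_\tau f(x)=\mathbb Ef(x+\sqrt\tau\,\Gamma)$, and put $g_\tau=P_\tau g_0$. Both convexity properties pass to $g_\tau$. Thus $\|D^2g_\tau\|_{\rm op}\le1$ for all $\tau>0$.

*Choice of $r$.* By (F1) and Lemma 8, the density of $\Gamma$ modulo $L$ is at most
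$$(2\pi)^{-n/2}\theta_L(1/2)=\theta_{L^*}(2\pi^2)\le2^{n/2}.$$
Integrating over the Voronoi cell gives
$$\mathbb E\exp\big(-2\pi e\,d(\Gamma)^2\big)\le2^{n/2}\int_{\mathbb R^n}e^{-2\pi e|x|^2}dx=e^{-n/2}.$$
By Jensen's inequality, $\mathbb E\,d(\Gamma)^2\ge n/(4\pi e)$. Hence $g_1(0)\ge\alpha n$, whereas $g_\alpha(0)\le\alpha n/2$. The heat equation and the mean value theorem give $\tau\in[\alpha,1]$ with $\operatorname{tr}D^2g_\tau(0)\ge\alpha n$.

Set $r=\tau/2$ and $g=g_r$. Then $H=D^2g_\tau$, which proves property 3. Property 4 says that $\langle\nabla g_\tau(v)-\nabla g_\tau(0),v\rangle=0$, which holds by periodicity.

*Derivative bounds.* For a bounded function $f$ with values in a Euclidean space, and any $\sigma>0$,
$$\partial_iP_\sigma f(x)=\sigma^{-1/2}\,\mathbb E\big[\Gamma_if(x+\sqrt\sigma\,\Gamma)\big].$$
Bessel's inequality gives $\|DP_\sigma f(x)\|^2\le\sigma^{-1}\sup|f|^2$. Fix $u$ and write $g_\sigma=P_{\sigma/2}g_{\sigma/2}$. Apply the inequality first to $f=\partial_uDg_{\sigma/2}$, and then to $f=\partial_uD^2g_{\sigma/2}$. Since partial derivatives commute, we get, for all $\sigma>0$,
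$$\|\partial_uD^2g_\sigma\|^2\le\frac2\sigma|u|^2,\qquad\|\partial_uD^3g_\sigma\|^2\le\frac8{\sigma^2}|u|^2 .$$
As $r\ge\alpha/2$, properties 1 and 2 follow. ∎

### 4.2. Proof of Proposition 10

We may assume $t\ge e$. Take $r,g,G,H,T$ from Lemma 11 and $X',Z,W,\Sigma$ from Lemma 5. All continuous Gaussian vectors below are independent of $(X,X')$. By (A) and (1),
$$\mathbb E|Z|^2=2sn,\qquad s\le\frac1{2t}.\tag{4}$$
We will show that, uniformly in $\lambda\in[0,1]$,
$$\mathbb E\,H(\lambda Z)[Z]\ge\Big(2\alpha-\frac C{\sqrt{\log t}}\Big)sn.\tag{5}$$
Since $Z\in L$, Lemma 11(4) says that the left side integrates to zero over $\lambda\in[0,1]$. So (5) bounds $t$ by an absolute constant.

**Step 1. The fluctuations of $\Sigma$.** Sum (B) over an orthonormal basis of the traceless symmetric matrices. There are $(n-1)(n+2)/2$ basis elements, so
$$\frac{n-1}n\,\mathbb E|X|^4\le\frac{(n-1)(n+2)}2\cdot\frac st .$$
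Nonzero vectors of $L$ have length at least $1$, so $\mathbb E|X|^4\ge\mathbb E|X|^2=sn$. Hence $t\le(n+2)/2\le n$. (This is the argument of [RS24].)

Put $\Xi=\Sigma-2sI$. Lemma 5, (B) and (C) give
$$\mathbb E\Xi=0,\qquad\mathbb E\|\Xi\|^2\le54sn,\qquad\mathbb E(\operatorname{tr}\Xi)^2\le54sn,\tag{6}$$
and $\mathbb E\langle A,\Xi\rangle^2\le\frac{2s}t\|A\|^2$ for traceless $A$.

Let $\mathcal V\subset\mathrm{Sym}$ be any deterministic subspace, with orthogonal projection $P_{\mathcal V}$. Split $\Xi$ into its traceless and scalar parts, and test the traceless part against an orthonormal basis of $\mathcal V$. Using $n\ge t$, we obtain
$$\mathbb E\|P_{\mathcal V}\Xi\|^2\le\frac{4s}t\dim\mathcal V+108s\le\frac{Cs}t(\dim\mathcal V+n).\tag{7}$$

**Step 2. The increments of $H$ lie close to a small subspace.** Consider the positive semidefinite operator
$$\mathcal K=\mathbb E\,T(G)T(G)^*$$
on $\mathrm{Sym}$. The domain of $T(x)$ has dimension $n$, so $\operatorname{tr}\mathcal K\le Cn$. Let $\mathcal V$ be the sum of the eigenspaces of $\mathcal K$ with eigenvalue greater than $t^{-1/2}$, and let $\Pi$ be the orthogonal projection onto $\mathcal V^\perp$. Then
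$$\dim\mathcal V\le Cn\sqrt t,\qquad\operatorname{tr}(\Pi\mathcal K\Pi\mathcal K)\le Cn/\sqrt t.\tag{8}$$
We claim that
$$\mathbb E\big\|\Pi\big(H(\lambda Z)-H(0)\big)\big\|^2\le\frac{Csn}{\log t}.\tag{9}$$

We have
$$H(\lambda Z)-H(0)=\int_0^\lambda\mathbb E_G\,T(\xi Z+G)Z\,d\xi.$$
So it suffices to prove, for each $\xi\in[0,1]$, that
$$J:=\mathbb E\big\|\mathbb E_G\,\Pi T(\xi Z+G)Z\big\|^2\le \frac{Csn}{\log t} .$$
Take independent copies $G_1,G_2$ of $G$, and put $Y_i=\xi Z+G_i$. Expanding the square gives
$$J=\mathbb E\langle Z,BZ\rangle,\qquad B=T(Y_1)^*\,\Pi\,T(Y_2).$$
The $n\times n$ matrix $B$ is a function of $Y=(Y_1,Y_2)$ alone, and $\|B\|_{\rm op}\le C_0$ for an absolute constant $C_0$.

Compare $B$ with $B_0=T(G_1)^*\Pi T(G_2)$. By independence, $\mathbb E\|B_0\|^2=\operatorname{tr}(\Pi\mathcal K\Pi\mathcal K)$. By Lemma 11(1) and (2), $\|B-B_0\|\le C|Z|$. So (4) and (8) give
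$$\mathbb E\|B\|^2\le Cn/\sqrt t.$$

Let $A(Y)$ be the matrix absolute value of $(B+B^T)/(2C_0)$. Then
$$0\le A(Y)\le I,\qquad J\le C_0\,\mathbb E\,A(Y)[Z],\qquad\mathbb E\operatorname{tr}A(Y)\le\frac{\sqrt n}{C_0}\,\mathbb E\|B\|\le Cnt^{-1/4}.$$
For a deterministic matrix $0\le A\le I$ we have $\frac12A[Z]\le A[X]+A[X']$. So (D) gives
$$\log\mathbb Ee^{\frac h2A[Z]}\le12e^{3h}s\operatorname{tr}A .$$
Apply Lemma 6 with $U=Z$, $k=2$ and $f(z,y)=\frac h2A(y)[z]$. This gives
$$\frac h2\,\mathbb E\,A(Y)[Z]\le\frac{2sn}r+Ce^{3h}t^{-1/4}sn .$$
The choice $h=\frac1{12}\log t$ yields $J\le Csn/\log t$. This proves (9).

**Step 3. Decoupling.** We claim that
$$\big|\mathbb E\,H(\lambda Z)[Z]-\mathbb E\,H(\lambda Z)[W]\big|\le Csn/\sqrt t.\tag{10}$$
Now let $Y=\lambda X+G$ and $m(Y)=\mathbb E[X\mid Y]$. Apply Lemma 6 with $U=X$, $k=1$ and $f(x,y)=2t\langle m(y),x\rangle$. By (1),
$$2t\,\mathbb E|m(Y)|^2\le\frac{sn}{2r}+t\,\mathbb E|m(Y)|^2.$$
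Hence $\mathbb E|m(Y)|^2\le Csn/t$.

The difference in (10) equals $4\,\mathbb E\langle X,H(\lambda Z)X'\rangle$. Since $X'$ is independent of $(X,Y)$,
$$\mathbb E\langle X,H(\lambda Z)X'\rangle=\mathbb E\langle X,D^2g(Y+\lambda X')X'\rangle=\mathbb E\langle m(Y),D^2g(Y+\lambda X')X'\rangle .$$
By Lemma 11(1), this has absolute value at most $\big(\mathbb E|m(Y)|^2\,\mathbb E|X'|^2\big)^{1/2}\le Csn/\sqrt t$. This proves (10).

**Step 4. Conclusion.** Put $\Delta=H(\lambda Z)-H(0)$. By Lemma 5, $\mathbb E[WW^T\mid Z]=\Sigma$. Since $\mathbb E\Xi=0$,
$$\mathbb E\,H(\lambda Z)[W]=\mathbb E\langle H(\lambda Z),\Sigma\rangle=2s\operatorname{tr}H(0)+2s\,\mathbb E\operatorname{tr}\Delta+\mathbb E\langle\Delta,P_{\mathcal V}\Xi\rangle+\mathbb E\langle\Pi\Delta,\Xi\rangle .$$
The first term is at least $2\alpha sn$. By Lemma 11(2), $\mathbb E\|\Delta\|^2\le Csn$. We bound the other three terms by Cauchy–Schwarz.

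* By (4), $|2s\,\mathbb E\operatorname{tr}\Delta|\le 2s\sqrt n\,(Csn)^{1/2}\le Csn/\sqrt t$.
* By (7) and (8), $|\mathbb E\langle\Delta,P_{\mathcal V}\Xi\rangle|\le (Csn)^{1/2}(Csn/\sqrt t)^{1/2}\le Csn\,t^{-1/4}$.
* By (9) and (6), $|\mathbb E\langle\Pi\Delta,\Xi\rangle|\le Csn/\sqrt{\log t}$.

Together with (10), these prove (5), and hence the proposition. ∎

## 5. Proof of Theorem 1

It remains to find a parameter $t$ at which extremal lattices satisfy (C) and (D). We do this by touching the graph of $\Phi$ from above with an explicit function.

### The barrier

Put $t_0=\max(2t_1,4\pi)$. For $t\ge\pi$ write $x=e^{t_0-t}$, and define
$$b(t)=\phi(t)+e^{-t_0}(x-1)_+^3,\qquad w(t)=e^{-t}(1+x^2).$$
The function $b$ is $C^2$ and equals $\phi$ on $[t_0,\infty)$. Its derivatives are
$$-b'=-\phi'+3e^{-t}(x-1)_+^2,\qquad b''=\phi''+3e^{-t}(x-1)_+^2+6e^{-t}x(x-1)_+ .$$
For $t\ge\pi$, the series defining $\theta_{\mathbb Z}$ gives $e^{-t}\le-\phi'(t)\le3e^{-t}$ and $\phi''(t)\le3e^{-t}$. Also $1+3(x-1)_+^2\ge(1+x^2)/3$. Therefore
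$$\tfrac13w\le-b'\le3w,\qquad b''\le9w,\qquad w(t-h)\le e^{3h}w(t).$$
It follows that, for $h\ge0$ with $t-h\ge\pi$,
$$b''(t)\le27|b'(t)|,\qquad b(t-h)-b(t)\le e^{3h}w(t)\le3e^{3h}|b'(t)|.\tag{11}$$

Stable lattices have no nonzero vector shorter than $1$. So Lemma 8 gives $\theta_L(t)-1\le e^{\pi-t}2^{N/2}$ for $t\ge\pi$, and $\Phi(t)\to0$ as $t\to\infty$. Thus $\Phi-b$ is continuous, tends to $0$ at infinity, and is nonnegative on $[t_0,\infty)$. It therefore attains a maximum $\varepsilon\ge0$ on $[\pi,\infty)$.

On $[\pi,t_0/2]$ we have $b\ge e^{t_0/2}/8>1$, while $\Phi\le\frac12\log2$. So every maximum point $t$ satisfies $t>t_0/2\ge\max(t_1,2\pi)$.

### Extremal lattices at a maximum point

**Claim.** *If $t$ is a maximum point of $\Phi-b$, then every lattice extremal at $t$ is isometric to some $\mathbb Z^n$.*

Suppose that $L$ is extremal at $t$, strictly stable, and of rank $n\ge2$. Lemma 7 gives (A) and (B).

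The function $u\mapsto\frac1n\log\theta_L(u)-b(u)$ is at most $\varepsilon$ on $[\pi,\infty)$, and it equals $\varepsilon$ at the interior point $t$. Its first and second derivatives there give
$$s=|b'(t)|,\qquad\operatorname{Var}|X|^2\le n\,b''(t).$$
With (11), this gives (C).

For $0<h\le t/2$, the maximality of $\Phi-b$ at $t$ and (11) give
$$\Phi(t-h)-\Phi(t)\le b(t-h)-b(t)\le3e^{3h}s .$$
So Lemma 9 gives (D). Since $t>t_1$, this contradicts Proposition 10.

By Lemma 7, every extremal lattice of rank at least $2$ is therefore an orthogonal sum of extremal lattices of smaller rank. The only stable lattice of rank $1$ is $\mathbb Z$. The claim follows by induction.

### End of the proof

At a maximum point, the claim gives $\Phi(t)=\phi(t)\le b(t)$. Hence $\varepsilon=0$. So $\Phi=\phi$ on $[t_0,\infty)$, and every $t\ge t_0$ is a maximum point. By the claim, the only extremal lattices at such $t$ are the lattices $\mathbb Z^n$. By (F1) and (2), both statements also hold for $t\le\pi^2/t_0$.

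Finally, let $L$ be weakly stable of rank $n$, take $N=n$, and let $t$ lie in either range. All slopes of $L$ are at most $0$, so (3) gives
$$\log\theta_L(t)\le n\Phi(t)=n\phi(t).$$
Since $\Phi$ is strictly decreasing, equality forces all slopes to vanish. In that case $L$ is stable and extremal, so it is isometric to $\mathbb Z^n$. ∎

## 6. Proofs of the consequences

We use the elementary bounds $e^{-t}\le\phi(t)\le2e^{-t}$ for $t\ge\pi$.

**Proof of Corollary 2.** If $n\phi(t_0)\ge\log(3/2)$, then $t=\pi\eta^*(\mathbb Z^n)^2$ is at least $t_0$. Theorem 1 gives $\theta_L(t)\le3/2$, with strict inequality unless $L$ is isometric to $\mathbb Z^n$. ∎

**Proof of Corollary 3.** Take $c=2e^{-t_0}$ and $t=\log(2n/m)\ge t_0$. By (F1) and Theorem 1, the number of lattice points in a ball of radius $\sqrt m$ is at most
$$e^{tm}\theta_L(t)\le\exp(tm+2ne^{-t})=(2en/m)^m.\qquad∎$$

**Proof of Theorem 4.** Let $L_+$ be the step of the Harder–Narasimhan filtration that carries the positive slopes. By (F1),
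$$h^0_\theta(L)\ge h^0_\theta(L_+)\ge-\log\det L_+=\sum_i\max(\mu_i,0).$$
By (2) and (3) with $N=n$,
$$h^0_\theta(L)\le\sum_i\Phi(\pi e^{-2\mu_i})=\sum_i\max(\mu_i,0)+\sum_i\Phi(\pi e^{2|\mu_i|}).$$
We have $\Phi(t)=\phi(t)\le2e^{-t}$ for $t\ge t_0$, and $\Phi(t)\le\frac12\log2$ for $\pi\le t\le t_0$. So $\Phi(t)\le Ce^{-t}$ for all $t\ge\pi$. This proves the first assertion.

If all $|\mu_i|\ge\frac12\log(t_0/\pi)$, then $\Phi(\pi e^{-2\mu_i})=\phi(\pi e^{-2\mu_i})$ for every $i$. This proves the second inequality. If equality holds, the filtration splits orthogonally by (F2), and each graded piece is a scaled copy of some $\mathbb Z^k$ by Theorem 1. ∎
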